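# Decoding Reed–Solomon Codes over GF(2^m) Beyond the Algebraic Soft-Decision Region

Claude

*Autonomous unpublished manuscript*

**Abstract.** List decoding of Reed–Solomon codes over $GF(2^m)$ is studied on a channel with bit errors and bit erasures. Two deterministic polynomial-time decoders are given, both valid for every evaluation set and every basis. The first works at every fixed rate. Whenever the Johnson radius is linear in the length $N$, it corrects $\Omega(N/m^{3/4})$ bit errors beyond that radius, whereas algebraic soft-decision decoding gains only $O(N/m)$ under any multiplicity assignment. The second corrects $\Omega(N)$ additional symbol errors with a list of bounded size. It applies on most of the error–erasure boundary of high rate codes and, without erasures, on an explicit infinite union of rate intervals. Hence the Johnson bound is not tight at every rate in characteristic two. Examples show that a linear gain with bounded lists is impossible at certain other points of the boundary.

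## I. Introduction

Reed–Solomon (RS) codes are usually defined over $GF(2^m)$ and transmitted bit by bit. Algebraic soft-decision decoding (ASD), developed by Koetter and Vardy [3] from the Guruswami–Sudan algorithm [2], can exploit this structure. Jiang and Narayanan [1, Theorem 6] proved that ASD of an $(N,K)$ code corrects $e$ bit errors and $f$ bit erasures if $e+f\le N$ and
$$e<N-f/2-\sqrt{(K-1)(N-f/2)}. \tag{1}$$
They also derived an outer bound for ASD, and multiplicities for general additive costs were optimized in [4]. For large $m$, the best possible multiplicities lead to a Johnson-type radius $e_J$, which is at least the right side of (1).

In large characteristic this barrier has recently been removed. Brakensiek, Chen, Putterman, Zhang and Zheng [5] introduced interpolation with hidden derivatives and reached list decoding capacity. Jeronimo [6] extended the method to list recovery; see [7] for an exposition, which includes Gabizon's first-order version. These decoders solve a differential equation, and that step requires large characteristic.

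The restriction is not an artifact. Zhu [9] found superpolynomial lists below capacity over $GF(2^m)$ at every rate. Alrabiah, Goyal and Guruswami [8] found them just beyond the Johnson radius at the rates $q^{-2}$ and $(1-1/q)^2$, where $q$ is a power of the characteristic. They left open whether this happens at every rate. Specially chosen evaluation sets can have small lists beyond the Johnson radius (see [10] and its references). To our knowledge, no polynomial-time decoder in characteristic two was known to pass the Johnson-type bounds for arbitrary evaluation sets.

In this paper we give two such decoders.

- At every fixed rate and for every erasure pattern with $e_J=\Omega(N)$, we correct $e_J+\Omega(N/m^{3/4})$ bit errors with list size $O(m)$ (Theorem 1).
- We correct $\Omega(N)$ symbol errors beyond the worst case value of $e_J$, with bounded list size, in two ranges (Theorem 2). For rates above $1/2$, the first range contains every boundary point with $e>0$ and $f(N-f)>3e^2$. The second has $f=0$ and contains about 64% of the rates in $(1/4,1)$. This answers the question of [8] negatively.

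The hidden derivative constraints are those of [5]. The new step is to interpolate linearly in Frobenius powers of the derivatives. This makes each derivative a single-valued function of the codeword symbol, so no differential equation has to be solved. The resultant computation behind Theorem 2 is an elementary form of the classical count of singular points of a foliation [16].

The paper is organized as follows. Section II reviews ASD and its radius, and Section III describes the interpolation. The two decoders are analyzed in Sections IV and V. Section VI gives limits to further improvement, and Section VII concludes.

## II. Reed–Solomon Codes and Algebraic Soft-Decision Decoding

### A. Notation

Let $\mathbb F=GF(2^m)$. Fix distinct $\gamma_1,\dots,\gamma_N\in\mathbb F$ and a basis of $\mathbb F$ over $GF(2)$. Put $k=K-1$; we always assume $k=\Omega(N)$. A *message* is a polynomial $g\in\mathbb F[X]$ of degree at most $k$. We write $\operatorname{wdeg}$ for the $(1,k)$-weighted degree. For $\Delta>0$, more than $\Delta^2/2k$ monomials $X^aY^b$ have weighted degree below $\Delta$.

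If symbol $j$ has $i_j$ erased bits, it has $\ell_j=2^{i_j}$ *candidates*, and $f=\sum_j i_j$. A *symbol error* is a position where $g(\gamma_j)$ is not a candidate. There are never more symbol errors than bit errors.

A *cover* of a set of messages is a nonzero $A\in\mathbb F[X,Y]$ with $A(X,g)=0$ for each $g$ in the set. Its $Y$-degree bounds the size of the set. In characteristic two its roots can be found in deterministic polynomial time [15]. Thus it suffices to compute covers.

### B. Weighted Interpolation

A *jet of depth $d$* at position $j$ is a residue class modulo $(X-\gamma_j)^d$. A jet of depth one is a *point* $(\gamma_j,y)$. For a real vector $w$ indexed by jets, let $w(g)$ be the sum of $w_P$ over the jets through which $g$ passes. Let $\|w\|$ be the Euclidean norm, and put
$$J_w(g)=2w(g)-\|w\|^2-k.$$
We ignore the harmless rounding of real weights to rationals. The following is the algorithm of [2], [3], with infinitely near points allowed.

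**Lemma 1.** *Let $w$ be supported on jets of depth at most $D$, and let $\eta>0$. Solving one linear system gives a cover of $\{g:J_w(g)\ge\eta N\}$ of $Y$-degree at most $3D(k+\|w\|^2)/(2\eta k)$. Jets of weight below $\eta/2D$ play no role in the system.*

*Proof:* Replacing $w$ by its positive part does not decrease $J_w$, so assume $w\ge0$. Put $u=3D/\eta$ and $\mu_P=\max(0,\lfloor uw_P-1/2\rfloor)$. Then
$$\mu_P(\mu_P+1)\le u^2w_P^2,\qquad \mu_P\ge uw_P-3/2. \tag{2}$$

We impose conditions in order of depth. Write $T=X-\gamma_j$ and $P=h+zT^{d-1}$ with $\deg h<d-1$. Let $a$ be the sum of $\mu$ over the proper truncations of $P$. The earlier conditions make $T^{-a}A(X,h+T^{d-1}Y)$ a polynomial, and we require it to have multiplicity at least $\mu_P$ at $(T,Y)=(0,z)$.

There are at most $u^2\|w\|^2/2$ conditions. So a nonzero solution exists with weighted degree below $\Delta=u(k+\|w\|^2)/2$, because $\Delta\ge u\sqrt k\,\|w\|$. If $J_w(g)\ge\eta N$, then $A(X,g)$ has at least $uw(g)-3DN/2\ge\Delta$ zeros and vanishes. ∎

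**Definition 1.** Let $x\ge0$ be supported on points, with total weight at most one at each position, and let $0<\eta\le1$. A set $\mathcal L$ of messages is *$\eta$-critical* for $x$ if $\bigl|\|x\|^2-k\bigr|\le\eta N$ and $x(g)\ge k-\eta N$ for all $g\in\mathcal L$.

**Lemma 2.** *Let $\mathcal L$ be $\eta$-critical for $x$, and let $\nu$ be supported on jets of depth at most $D$. We can compute a cover, of $Y$-degree $O(D/\eta)$, of all $g\in\mathcal L$ that violate*
$$|\nu(g)-\langle\nu,x\rangle|\le2\|\nu\|\sqrt{\eta N}. \tag{3}$$

*Proof:* Assume $\nu\neq0$ and put $\rho=2\sqrt{\eta N}/\|\nu\|$. We have $J_x(g)\ge-3\eta N$ and
$$J_{x\pm\rho\nu}(g)=J_x(g)\pm2\rho\bigl(\nu(g)-\langle\nu,x\rangle\bigr)-4\eta N.$$
If (3) fails, one of these two values is at least $\eta N$. Apply Lemma 1 to both vectors. ∎

We call this computation *testing* $\nu$. Our decoders store a sequence of polynomials, and a *survivor* is a member of $\mathcal L$ that is a root of none of them. Survivors satisfy (3) for every tested vector. We will show that there are eventually no survivors, so the product of the stored polynomials covers $\mathcal L$.

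### C. The Radius of ASD

For $0\le\lambda\le1$ put
$$x_j=\min(\lambda,1/\ell_j),\qquad \kappa(\lambda)=\sum_j\ell_jx_j^2,\qquad e(\lambda)=\sum_j(1-\ell_jx_j).$$
Then $\kappa(\lambda)=\sum_jx_j-\lambda e(\lambda)\le\lambda N$, and $d\kappa=-2\lambda\,de$.

**Definition 2.** Suppose $n^*=\sum_j1/\ell_j>k$, and choose $\lambda$ with $\kappa(\lambda)=k$. The *Johnson radius* of the erasure pattern is $e_J=e(\lambda)$.

Give each candidate at position $j$ the weight $x_j$. Then $\|x\|^2=k$, and a message with $e$ symbol errors satisfies
$$x(g)\ge k-\lambda(e-e_J),\qquad J_x(g)\ge2\lambda(e_J-e). \tag{4}$$
Thus ASD reaches $e_J$. By Cauchy–Schwarz, $\sqrt{kn^*}\ge\sum_jx_j\ge n^*-e_J$. Since $n^*\ge N-f/2$, the radius $e_J$ is at least the right side of (1). If the erased bits lie in distinct symbols and $4k>N+f$, then
$$e_J=N-f-\sqrt{(k-f/2)(N-f)}. \tag{5}$$

The next lemma, in the spirit of [1], [4], shows that ASD can do little more. Recall from [1], [3] that a multiplicity matrix $M$ has cost $C_M=\sum_PM_P(M_P+1)/2$. Its score $S$ on a word is the sum of its entries along that word, and the infinite cost decoding condition is $S\ge\sqrt{2kC_M}$.

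**Lemma 3.** *Let $k\ge\delta N$, let $m$ be large in terms of $\delta$, and let $e\ge e_J+2N/(\delta m)+1$. Every $M\ne0$ fails the decoding condition on some word within $e$ bit errors of the received word.*

*Proof:* Choose $\lambda'$ with $\kappa(\lambda')=k-2N/m$. Then $\lambda'\ge\delta/2$, so $e(\lambda')\le e_J+2N/(\delta m)$.

Give each candidate probability $\min(\lambda',1/\ell_j)$. Spread the remaining probability at each position evenly over the symbols with one bit error. Where some probability remains, $\ell_j<2/\delta$, so there are at least $m/2$ such symbols. The resulting vector $z$ has $\|z\|^2\le k$.

Some random word with marginals $z$ always has at most $\lceil e(\lambda')\rceil$ errors, because the vector of error probabilities is a convex combination of binary vectors of at most that weight. Its expected score is $\langle M,z\rangle\le\sqrt k\,\|M\|<\sqrt{2kC_M}$. ∎

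## III. Interpolation with Frobenius Powers of Derivatives

In this section $\mathcal L$ is $\eta$-critical for $x$, and $H$ is a set of $O(N)$ points such that
$$a=\sum_{P\in H}x_P,\qquad v=a-k=\Omega(N).$$
We choose positive integers $I$ and $u$ and a power of two $Q$. We assume that
$$\theta=\frac{u\eta}{Q}+\frac1Q+\frac{IQ}{u}+\sqrt\eta$$
is smaller than a suitable constant. Put $\mu_P=\max(0,\lfloor ux_P-1/2\rfloor)$ and $\Delta=\lfloor u(k-\eta N)-3N/2\rfloor$. By (2), $\mu(g)\ge\Delta$ for $g\in\mathcal L$.

Let $g^{[i]}$ denote the Hasse derivative. For $P=(\gamma,y)$ and $A\in\mathbb F[X,Y,Z_1,\dots,Z_I]$, let $\operatorname{val}_PA$ be the order in $T$ after substituting
$$X=\gamma+T,\qquad Y=y+TZ_1+\dots+T^IZ_I+T^{I+1}Z_{I+1},$$
where $Z_{I+1}$ is a new variable. This order is additive on products. On $\mathbb F[X,Y]$ it equals the multiplicity $\operatorname{mult}_P$. If $g(\gamma)=y$, then $y=g(X+T)=\sum_ig^{[i]}(X)T^i$. Hence, as in [5], $A(X,g,g^{[1]},\dots,g^{[I]})$ vanishes at $\gamma$ to order at least $\operatorname{val}_PA$.

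Let $\mathcal A$ be the space of polynomials
$$A=A_0(X,Y)+\sum_{i=1}^IA_i(X,Y)Z_i^Q \tag{6}$$
satisfying the following linear conditions:

- $\operatorname{wdeg}A_0<\Delta$, and $\operatorname{wdeg}A_i<\Delta-Qk$ for $i\ge1$;
- $\operatorname{val}_PA\ge\mu_P$ for $P\in H$;
- $\operatorname{mult}_PA_i\ge\mu_P$ for all $i$ and all $P\notin H$.

All coefficients have $Y$-degree below $u$. Counting zeros shows that $A(X,g,g^{[1]},\dots,g^{[I]})=0$ for every $A\in\mathcal A$ and $g\in\mathcal L$.

**Lemma 4.** *(a) $\dim\mathcal A\ge IuQ\,(v-O(\theta)N)$.*

*(b) If a polynomial (6) involves no $Z_h$ with $h>i$, where $i\geq1$, then $\operatorname{mult}_PA_i\ge\operatorname{val}_PA-Q$. This holds for every power of two $Q$, including $Q=1$.*

*Proof:* (a) Let $P\in H$, let $\mu=\mu_P$, and let $\mathfrak m$ be the ideal of $P$. The form $\Lambda_i=Y+y+\sum_{h\le i}T^hZ_h$ has valuation $i+1$, and $\Lambda_i^Q$ has the shape (6). If $\mu\ge(I+1)Q$, the module of polynomials (6) with valuation at least $\mu$ therefore contains $\mathfrak m^\mu$, $\mathfrak m^\mu Z_i^Q$ and $\mathfrak m^{\mu-(i+1)Q}\Lambda_i^Q$.

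Filter this module by the largest index $i$ that occurs. For $i\ge1$, the leading coefficients contain the ideal $\mathfrak m^\mu+T^{iQ}\mathfrak m^{\mu-(i+1)Q}$. In each of the $Q$ degrees just below $\mu$, this ideal has at least $\mu-(I+1)Q$ monomials. So $P$ imposes at most
$$(I+1)\frac{\mu(\mu+1)}2-IQ\bigl(\mu-(I+1)Q\bigr)$$
conditions. This bound is trivially true for smaller $\mu$. By (2), the total number of conditions is at most
$$(I+1)u^2(k+\eta N)/2-IuQa+O(I^2Q^2N).$$
The number of unknowns is at least
$$\frac{\Delta^2+I(\Delta-Qk)^2}{2k}\ge(I+1)\frac{u^2k}2-IuQk-O\bigl(I(u^2\eta+u)N\bigr).$$
Subtracting gives (a).

(b) After the substitution, replace $Z_i$ by $Z_i+TS$ and $Z_{i+1}$ by $Z_{i+1}+S$, where $S$ is a new variable. This fixes $Y$ and preserves orders in $T$. It changes $A$ by $A_iT^QS^Q$, which must therefore have order at least $\operatorname{val}_PA$. ∎

## IV. Decoding Bit Errors at All Rates

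We first show that the derivatives of a survivor are determined by its values. Let $C$ be a large integer constant, and take
$$CI\le Q<2CI,\qquad u=CI^2Q,\qquad \eta=c_1/I^3,$$
where $0<c_1\le C^{-2}$ is a constant. Then $\theta\le4/(CI)$.

We use the following result of Forney [13]. Let $W$ be a vector of $I+1$ coprime polynomials in $Y$ over a field, of maximum degree $d$. The polynomial vectors orthogonal to $W$ have a basis with degrees $d_1,\dots,d_I$ such that $\sum d_i=d$. The orthogonal vectors of degree below $u$ are the combinations $\sum p_ib_i$ of this basis with $\deg p_i<u-d_i$.

**Lemma 5.** *After storing polynomials of total $Y$-degree $O(I^4)$, either there is no survivor, or we obtain $W_0,\dots,W_I\in\mathbb F[X,Y]$, with no common factor and of $Y$-degree below $u$, such that every survivor satisfies*
$$W_0(X,g)\,(g^{[i]})^Q=W_i(X,g),\qquad 1\le i\le I. \tag{7}$$

*Proof:* Test the indicator of $H$. Survivors then pass through at most $a+O(\theta)N$ points of $H$.

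A nonzero element of $\mathcal A$ free of the $Z_i$ is a cover, so assume there is none. Let $\mathcal U_i$ be the space of coefficients $A_i$ of those $A\in\mathcal A$ that involve no $Z_h$ with $h>i$. Then $\dim\mathcal A=\sum_{i=1}^I\dim\mathcal U_i$. For each nonzero $\mathcal U_i$, store an element $B_i\neq0$ of least weighted degree.

Suppose $g$ survives. By Lemma 4(b), the nonzero polynomial $B_i(X,g)$ has at least $\Delta-Q(a+O(\theta)N)$ zeros. So the weighted degrees occurring in $\mathcal U_i$ lie between this number and $\Delta-Qk$. They take at most $Q(v+O(\theta)N)$ values.

Order monomials by weighted degree and then by $Y$-degree. Let $\rho_i\le u$ be the number of $Y$-exponents among the leading monomials of $\mathcal U_i$. Then $\dim\mathcal U_i\le\rho_iQ(v+O(\theta)N)$. For large $C$, Lemma 4(a) gives
$$\sum_i\rho_i\ge Iu(1-O(\theta))>(I-1)u. \tag{8}$$
In particular every $\mathcal U_i$ is nonzero. Elements of $\mathcal U_i$ with distinct leading $Y$-exponents are independent over $\mathbb F(X)$. Hence the $\mathbb F(X)$-span of $\mathcal A$ has dimension at least $\sum_i\rho_i$.

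The coefficient vectors of $\mathcal A$ have rank $I$ or $I+1$ over $\mathbb F(X,Y)$. If the rank is $I+1$, a nonzero maximal minor is a cover. Otherwise let $W$ be the primitive polynomial vector orthogonal to them, and let $d$ be its $Y$-degree. Apply Forney's result over $\mathbb F(X)$. Since $\mathcal A$ has rank $I$, every $d_i$ is below $u$. Therefore $Iu-d\ge\sum_i\rho_i$, and (8) gives $d<u$.

Finally, the $I$ relations with leading coefficients $B_i$ stay independent at $Y=g$. Both $W(X,g)$ and $(1,(g^{[1]})^Q,\dots,(g^{[I]})^Q)$ are orthogonal to them, which proves (7). ∎

**Theorem 1.** *For every $\delta>0$ there is $c>0$ with the following property. Take any RS code over $GF(2^m)$ with $k\ge\delta N$, any basis, and any received word whose erasure pattern has $e_J\ge\delta N$. Then $O_\delta(m)$ codewords lie within*
$$e_J+cN/m^{3/4}$$
*bit errors of the received word. They can be listed deterministically in time polynomial in $N$ and $m$.*

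*Proof:* Take $I=\lceil m^{1/4}\rceil$. We decode $e_J+\eta N$ bit errors, with $\eta$ as above. Let $\lambda$ and $x$ be as in Definition 2, and note that $\lambda\ge\delta$.

By (4), Lemma 1 covers the messages with at most $e_J-\eta N/(2\delta)$ symbol errors. Let $\mathcal L$ consist of the other messages within the decoding radius. It is $\eta$-critical by (4). Each of its members has only $O(\eta N)$ symbols with more than one bit error.

Call position $j$ *open* if $\ell_j\lambda<1$. Let $H$ consist of the candidates at positions with $\ell_j\le2/\delta^2$; these include the open positions. At an open position, $\ell_j\lambda(1-\lambda)\ge\lambda(1-\ell_j\lambda)$. Hence
$$v=\sum_{P\in H}x_P(1-x_P)-\sum_{P\notin H}x_P^2\ge\lambda e_J-\delta^2N/2\ge\delta^2N/2,$$
and Lemma 5 applies.

A *neighbor* is a point at an open position with exactly one bit error. There are at most $m/\delta$ neighbors per position, and $x$ vanishes on them. Test the indicator of the candidates at open positions. A survivor then has at least $e_J-O(\sqrt\eta)N$ symbol errors at open positions. For small $c_1$, it therefore passes through at least $\delta N/2$ neighbors.

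Call a neighbor *singular* if all $W_i$ vanish there. The $W_i$ are not all divisible by $X-\gamma_j$, so each position has fewer than $u$ singular neighbors. If a survivor passes through a nonsingular neighbor $P=(\gamma,y)$, then (7) forces $W_0(P)\ne0$ and
$$g^{[i]}(\gamma)=\bigl(W_i(P)/W_0(P)\bigr)^{1/Q}.$$
These roots are unique, so $P$ determines the jets of $g$ of depths $1,\dots,I+1$.

Let $\nu_1$ be the indicator of the singular neighbors. Let $\nu_2$ be the indicator of all the jets determined in this way by nonsingular neighbors. Both are orthogonal to $x$. After testing them, (3) bounds the number of neighbors on a survivor by
$$\nu_1(g)+\frac{\nu_2(g)}{I+1}\le2N\sqrt{u\eta}+2N\sqrt{\frac{m\eta}{\delta(I+1)}}\le2N\sqrt{c_1}\,\bigl(\sqrt2\,C+\delta^{-1/2}\bigr).$$
For small $c_1$ this is below $\delta N/2$, so there is no survivor.

The stored polynomials have total $Y$-degree $O(I^4)=O(m)$. All steps are linear algebra, gcd computations or root finding on inputs of polynomial size. ∎

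**Remark 1.** By Lemma 3, this radius exceeds that of every multiplicity assignment once $m$ is large. The theorem is false for symbol errors: the superpolynomial lists of [8] occur at distance $e_J+O(N^{3/4})$.

## V. A Linear Gain over the Mixed Error and Erasure Channel

Fix a rate $R$ and an erasure fraction $\phi\geq0$ with $(1+\phi)/4<R<1-\phi/2$. Put
$$\alpha=\sqrt{\frac{R-\phi/2}{1-\phi}},\qquad\beta=1-\alpha\in(0,1/2).$$
For $k=\lfloor RN\rfloor$ and $f=\lfloor\phi N\rfloor$, the radius (5) is $\beta(1-\phi)N+O(1)$. Constants in $O(\cdot)$ now depend only on $R$ and $\phi$.

For small $\varepsilon>0$, take
$$I=1,\qquad 1/\varepsilon\le Q<2/\varepsilon,\qquad d=\lceil1/\varepsilon\rceil,\qquad u=dQ,\qquad\eta=\varepsilon^4,$$
and let $N\ge1/\eta$. Then $\theta$, $d\sqrt\eta$ and $d^3\eta$ are all $O(\varepsilon)$.

The next three lemmas concern the following situation.

- There are $n_0=(1-\phi)N+O(\eta N)$ unerased positions, whose candidate has weight $\alpha$.
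- There are $n_1=\phi N+O(\eta N)$ positions with one erased bit, whose two candidates have weight $1/2$.
- All other weights vanish, $H$ is the support of $x$, and $\mathcal L$ is $\eta$-critical.

Here $v=(\alpha\beta(1-\phi)+\phi/2)N+O(\eta N)$, so Section III applies. We write $Z=Z_1$.

### A. A First-Order Equation

**Lemma 6.** *After storing polynomials of $Y$-degree bounded in terms of $\varepsilon$, either there is no survivor, or we obtain coprime $U\ne0$ and $V$ in $\mathbb F[X,Y]$, of $Y$-degree below $d$, with the following properties.*

*(a) Every survivor satisfies $U(X,g)\,g'=V(X,g)$.*

*(b) Both $t=\deg_YU$ and $\tau=\max(t,\deg_YV-2)$ are even.*

*(c) Put $s_P=\min(\operatorname{mult}_PU,\operatorname{mult}_PV)$ and $\sigma=\sum_Px_Ps_P$. Then*
$$\operatorname{wdeg}U\le\sigma+O(\varepsilon)N,\qquad\operatorname{wdeg}V\le\sigma+k+O(\varepsilon)N.$$

*Proof:* (a) By Lemma 4, $\mathcal A\neq0$. A nonzero element with $A_1=0$ is a cover. So is the determinant of two elements independent over $\mathbb F(X,Y)$. If neither exists, fix $A\neq0$ in $\mathcal A$ and store $A_1$.

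Write $A_0/A_1=G^{Q/q}$, where $G\in\mathbb F(X,Y)$ and $q$ is the smallest possible power of two. Survivors satisfy $(g')^q=G(X,g)$. The left side has derivative zero; for $q=1$ this is because $g''=0$ in characteristic two. So $G_X+g'G_Y$ vanishes at $Y=g$, and hence so does
$$\Phi=G_X^q+G\,G_Y^q.$$
If $\Phi\ne0$, its numerator covers the survivors.

Suppose $\Phi=0$ and $q>1$. Then $G$ is not a square, so $(G_X,G_Y)\ne(0,0)$. It follows that $G_Y\neq0$ and $G=(G_X/G_Y)^q$, which is a square. This is a contradiction, so $q=1$. Write $G=V/U$ in lowest terms.

(b) The identity $\Phi=0$ reads
$$U(V_XU+VU_X)=V(V_YU+VU_Y).$$
Hence $U$ divides $U_Y$, so $U_Y=0$ and $t$ is even. What remains is $V_XU+VU_X=VV_Y$. If $\deg_YV$ is odd, comparing $Y$-degrees gives $\deg_YV\le t+1$. Thus $\tau$ is even.

(c) One of $U,V$ is not divisible by $X-\gamma_j$, so $s_P<d$. By Lemma 4(b) with $Q=1$, both $U$ and $V$ have multiplicity at least $\operatorname{val}_P(UZ+V)-1$. This valuation is therefore at most $\nu_P=s_P+1$. Test this vector $\nu$, supported on $H$.

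Put $\omega=\max(\operatorname{wdeg}U+k,\operatorname{wdeg}V)$. Every element of $\mathcal A$ is $B\,(UZ+V)^Q$, where
$$\operatorname{wdeg}B<\Delta-Q\omega,\qquad\operatorname{mult}_PB\ge\mu_P-Q\nu_P.$$
Each weighted degree has at most $u$ monomials of $Y$-degree below $u$. By Lemma 4(a), some such $B\neq0$ has weighted degree at most $\Delta-Q(\omega+v-O(\varepsilon)N)$. Store it.

For a survivor, $B(X,g)$ is nonzero and has at least $\Delta-Q\nu(g)$ zeros. With (3), this gives
$$\omega+v\le\nu(g)+O(\varepsilon)N\le\sigma+a+O(\varepsilon)N.$$
Since $a-v=k$, (c) follows. ∎

### B. Counting Common Zeros

At $P=(\gamma,y)$ use the coordinates $T=X+\gamma$ and $\hat Y=Y+y$. Let $U_s,V_s$ be the homogeneous parts of $U,V$ of degree $s=s_P$. Call $P$ *radial* if
$$U_s=Th,\qquad V_s=\hat Yh$$
for a nonzero form $h$. Equivalently, $zU_s(1,z)+V_s(1,z)$ is the zero polynomial.

A position in the support of $x$ is *regular* if its candidates are radial and, in case it is unerased, $T\nmid U$. At a radial point, $s_P\ge1$ and $U(\gamma,Y)$ vanishes to order at least $s_P+1$. So at a regular unerased position,
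$$1\le s_P\le t-1. \tag{9}$$

**Lemma 7.** *After two more tests, if a survivor remains, all but $O(d\eta N)$ positions are regular.*

*Proof:* Let $S$ be the set of nonradial points of $H$. If a survivor passes through $P\in S$, then by Lemma 6(a) the value $g'(\gamma)$ is one of at most $d$ roots of $zU_s(1,z)+V_s(1,z)$. Let $\nu$ be $-1$ on $S$ and $+1$ on the corresponding jets of depth two. Then
$$\nu(g)=0,\qquad\langle\nu,x\rangle\le-|S|/2,\qquad\|\nu\|^2\le(d+1)|S|.$$
Testing $\nu$ gives $|S|=O(d\eta N)$.

Next let $S'$ be the set of unerased positions with $T\mid U$. At such a position, $g(\gamma)$ is a root of the nonzero polynomial $V(\gamma,Y)$. Let $\nu$ indicate these roots and the received symbols, over all positions of $S'$. Then
$$\nu(g)=|S'|,\qquad\langle\nu,x\rangle=\alpha|S'|,\qquad\|\nu\|^2\le d|S'|.$$
Testing $\nu$ gives $|S'|=O(d\eta N)$. ∎

In particular, for small $\varepsilon$ there is a regular unerased position, and $\tau\ge t\ge2$ by (9). Comparing the degree of the resultant of $U$ and $V$ with its forced zeros gives the next lemma, whose proof is in Appendix A. Sums below run over the regular unerased positions.

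**Lemma 8.** *If a survivor remains, then*
$$\sum\psi(s_P)-\frac{\tau n_1}{2}\ge-O(\tau\varepsilon)N, \tag{10}$$
*where $\psi(s)=1-s+(\tau+1)\alpha^2-(s-(\tau+1)\alpha)^2$. If also $n_1=0$ and $\deg_YV\le t+1$, then*
$$\sum\chi(s_P)\ge-O(t\varepsilon)N, \tag{11}$$
*where $\chi(s)=1-\beta s-(s-t\alpha)^2$.*

### C. The Decoding Region

**Theorem 2.** *Let $R,\phi,\beta$ be as above, and let $t_0$ be the largest even integer not exceeding $1/\beta$. Assume one of the following:*

*(i) $\phi>2(1+1/t_0)\,\beta^2(1-\phi)$;*

*(ii) $\phi=0$, and $\beta$ lies in none of the intervals $[1/t,\ (t+1)/t^2]$ with $t=4,6,8,\dots$*

*Then there are constants $c>0$ and $L$ such that the following holds for all large $N$. Take any RS code over any $GF(2^m)$ with $k\le RN$, any basis, and any received word with at most $\phi N$ erased bits. At most $L$ codewords have at most*
$$\bigl(\beta(1-\phi)+c\bigr)N$$
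*symbol errors. They can be listed deterministically in time polynomial in $N$ and $m$.*

*Proof:* By enlarging the code and erasing more bits, assume $k=\lfloor RN\rfloor$ and $f=\lfloor\phi N\rfloor$. We choose $\varepsilon$ small, and then $c$ small in terms of $\eta=\varepsilon^4$. Let $\mathcal L$ be the required list.

We first dispose of patterns with many multiply erased symbols. Put $\xi=\sum_j\max(0,i_j-1)$, so that there are $n_0=N-f+\xi$ unerased positions. Let $w$ be $\alpha$ on unerased symbols and $1/\ell_j$ on the candidates of erased symbols. Each symbol error lowers $w(g)$ by at most $\alpha$. Also $2^{-i}\ge i/2-3(i-1)/4$ for $i\ge1$. So a message in $\mathcal L$ with $e$ symbol errors satisfies
$$J_w(g)\ge(1-\beta^2)n_0+\frac f2-\frac{3\xi}4-2\alpha e-k\ge\Bigl(\frac14-\beta^2\Bigr)\xi-O(cN).$$
If $\xi$ exceeds a suitable constant multiple of $cN$, Lemma 1 covers $\mathcal L$.

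Otherwise let $x$ be the restriction of $w$ to positions with $\ell_j\le2$. Then $f-2\xi\le n_1\le f$, and
$$\|x\|^2=k+O(cN),\qquad x(g)\ge k-O(cN).$$
We are now in the situation of Lemmas 6–8. Suppose a survivor remains.

In case (i), put $r=\tau-s$, which is at least $1$ by (9). Expanding $\psi$ gives
$$\psi(s)=\tau\beta^2+\bigl[1-r+\beta^2-(r-(\tau+1)\beta)^2\bigr].$$
The bracket is at most $\beta^2$. It is positive only if $r=1$ and $\tau<1/\beta<\tau+2$, which forces $\tau=t_0$. Hence $\psi(s)\le\tau(1+1/t_0)\beta^2$. Dividing (10) by $\tau N$ gives
$$(1+1/t_0)\beta^2(1-\phi)-\phi/2\ge-O(\varepsilon).$$
This contradicts (i) for small $\varepsilon$. The contradiction in case (ii) is derived in Appendix B.

Thus there is no survivor. The total $Y$-degree of the stored polynomials is bounded in terms of $\varepsilon$ and $c$, and this bound is $L$. ∎

Since $t_0\geq2$, condition (i) holds whenever the boundary point $(e,f)=(\beta(1-\phi)N,\phi N)$ satisfies $f(N-f)>3e^2$.

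**Example 1.** Let $R=0.94$. The boundary of the ASD region runs over $0\le\phi\le0.12$. Condition (i) holds for all $0.002\le\phi<0.12$.

**Corollary 1.** *Let $1/4<R<1$, and suppose $1-\sqrt R\notin[1/t,(t+1)/t^2]$ for every even $t\ge4$. Then every sufficiently long RS code of rate $R$ in characteristic two can be decoded from a fraction $1-\sqrt R+c(R)$ of symbol errors, where $c(R)>0$. The list size is bounded and the running time is polynomial.*

The first admissible intervals of rates are $(1/4,\,121/256)$, $(9/16,\,841/1296)$ and $(25/36,\,3025/4096)$. The left endpoints $1/4$ and $9/16$ cannot be included, by [8].

## VI. Limits of the Decoding Region

The strongest statement one could hope for is a linear gain with bounded lists along the entire boundary. We show that this is false, even for bit errors. Part (a) below combines the BCH argument of [11] with a descent to a subspace like that in [9]. Part (b) adapts the hyperplane polynomials of [12], [8] to a prescribed basis.

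**Theorem 3.** *Let $N=2^m$, let the evaluation set be $\mathbb F$, and fix any basis.*

*(a) Fix an integer $s\ge0$ and $\varepsilon>0$, and let $k\ge(1-2^{-s-1}+\varepsilon)N$. Some pattern of $N/2^s$ bit erasures, with no errors, is consistent with $2^{N^{\Omega(1)}}$ codewords.*

*(b) Let $t=2^j\geq2$, where $j\mid m$ and $m\ge2j$, and let $k=(1-1/t)^2N$. Some word without erasures has at least $m/(t-1)$ codewords at exactly $e_J=N/t$ bit errors.*

*Proof:* (a) Choose $b\geq1$ with $2^{-b-1}\le\varepsilon$. Consider the exponents whose $m$-bit expansions, read cyclically, have at least $b$ zeros after every one. There are at least $2^{\lfloor m/(b+1)\rfloor}$ of them. They are closed under doubling modulo $N-1$, and each is at most $(1/2+\varepsilon)N$. Hence the $GF(2)$-valued polynomials of degree at most $(1/2+\varepsilon)N$ form a binary space of dimension $N^{\Omega(1)}$.

Translations act on this space as commuting involutions, and an involution of a binary space fixes a subspace of at least half the dimension. So the polynomials invariant under a fixed additive subgroup $\Gamma$ of size $2^s$ still have dimension $N^{\Omega(1)}$.

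Each invariant polynomial is $p(\pi(X))$, where $\pi=\prod_{z\in\Gamma}(X-z)$. Here $p$ is binary on the subgroup $\Omega_0=\pi(\mathbb F)$ of size $N/2^s$, and $\deg p\le(1/2+\varepsilon)N/2^s$. The polynomial $\prod_{z\notin\Omega_0}(X-z)$ is a nonzero constant on $\Omega_0$. Scale it so that this constant is a basis element, and multiply by $p$. The product has degree at most $k$, and its bits vanish except for one fixed bit at each position of $\Omega_0$.

(b) Let $\operatorname{Tr}$ be the trace to $GF(t)$. For $z\ne0$, the polynomial $h_z=1+\operatorname{Tr}(zX)^{t-1}$ is the indicator of a set of $N/t$ elements. Its leading term is $(zX)^{N-N/t}$, and its other terms have degree at most $k$.

The coefficients $z^{N-N/t}$ range over a subgroup of index $t-1$ in $\mathbb F^*$. Some coset, say that of $y$, contains at least $m/(t-1)$ basis elements $b$. For each such $b$, choose $z$ with $bz^{N-N/t}=y$. Then $yX^{N-N/t}+bh_z$ is a message. Its codeword differs from the evaluation of $yX^{N-N/t}$ in exactly $N/t$ bits, and different $b$ give different codewords. ∎

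**Remark 2.** With no errors, (1) reads $f<2(N-k)$. Part (a) shows that no linear improvement of this bound is possible at the rates $1-2^{-s-1}$, so the restriction $\beta>0$ in Theorem 2 is needed. Part (b) shows that the list size $O(m)$ in Theorem 1 has the optimal order.

## VII. Conclusion

We have shown that the ASD region is not the limit of polynomial-time decoding of RS codes over $GF(2^m)$. For bit errors it can be exceeded at every fixed rate, whenever the Johnson radius is linear in $N$. On the ranges of Theorem 2 it can be exceeded by a constant fraction of the length, with bounded lists.

The results are asymptotic, the constants are small, and we make no claim for practical lengths. The classification is also incomplete. Without erasures, we do not decide whether a linear gain is possible at rates $R\le1/4$ or in the intervals excluded by Corollary 1, apart from the rates where [8] rules it out for symbol errors. The excluded intervals contain $R=1/2$. We also do not know whether the exponent $3/4$ in Theorem 1 can be lowered.

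## Appendix A: Proof of Lemma 8

We use two facts about local intersection numbers $(F\cdot G)_P$ of coprime polynomials [14].

First, the order of $\operatorname{Res}_Y(F,G)$ at $\gamma$ is at least the sum of $(F\cdot G)_P$ over the points above $\gamma$.

Second, suppose the lowest forms $F_a,G_b$ at $P$ have degrees $a,b$ and share a factor $h$ of degree $c$. Then
$$(F\cdot G)_P\ge ab+c. \tag{12}$$
To see this, consider the map $(A,B)\mapsto AF+BG$ from $\mathcal O/\mathfrak m^b\times\mathcal O/\mathfrak m^a$ to $\mathcal O/\mathfrak m^{a+b}$, where $\mathcal O$ is the local ring at $P$. Its cokernel has dimension $ab$ plus the dimension of its kernel, and this is at most $(F\cdot G)_P$. The kernel contains $(EG_b/h,\,EF_a/h)$ for every form $E$ of degree $c-1$.

At a radial point, (12) gives
$$(U\cdot V)_P\ge s^2+s-1,\qquad\text{and}\qquad\bigl((U/T)\cdot V\bigr)_P\ge s^2-1\ \text{ if }T\mid U.$$

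Let $\mathcal R(X)$ be the Sylvester determinant of $U,V$ with formal $Y$-degrees $\tau$ and $\tau+2$. It is nonzero, because $U,V$ are coprime and one of the formal degrees is attained. By Lemma 6(c),
$$\deg\mathcal R\le(\tau+2)\sigma+\tau(\sigma+k)-\tau(\tau+2)k+O(\tau\varepsilon)N.$$
Substituting $k=\|x\|^2+O(\eta N)$, this becomes
$$\deg\mathcal R\le\sum_{P\in H}\bigl[2(\tau+1)x_Ps_P-\tau(\tau+1)x_P^2\bigr]+O(\tau\varepsilon)N.$$
From each position's share of this sum, subtract the order of $\mathcal R$ at that position. The total of these differences is at least $-O(\tau\varepsilon)N$. We now bound each difference from above.

*Irregular positions* contribute at most $O(d^2)$ each. By Lemma 7, they contribute $O(d^3\eta N)=O(\varepsilon)N$ in all.

*A regular unerased position* contributes at most
$$2(\tau+1)\alpha s-\tau(\tau+1)\alpha^2-(s^2+s-1)=\psi(s).$$

*A regular erased position* has two radial points, of orders $s_1,s_2$. Put $b_i=s_i-\tau/2$; these are integers because $\tau$ is even. Subtracting $\sum_i(s_i^2+s_i-1)$ from the share of the position leaves
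$$2-\tau/2-b_1^2-b_2^2.$$

If $T\nmid U$, counting the zeros of $U(\gamma,Y)$ gives $s_1+s_2+2\le\tau$. Then $b_1+b_2\le-2$, so $b_1^2+b_2^2\ge2$. The contribution is at most $-\tau/2$.

If $T\mid U$, then $\mathcal R=T^{\tau+2}\operatorname{Res}(U/T,V)$. Its order is at least $\tau+2+\sum_i(s_i^2-1)$, which exceeds the amount already subtracted by $2-b_1-b_2$. The contribution is at most $-\tau/2-\sum_i(b_i^2-b_i)\le-\tau/2$.

Adding the contributions proves (10).

For (11), use the formal degrees $t$ and $t+1$. The degree bound becomes $(2t+1)\sigma-t^2k+O(t\varepsilon)N$. A regular position now contributes at most
$$(2t+1)\alpha s-t^2\alpha^2-(s^2+s-1)=\chi(s).\qquad∎$$

## Appendix B: Proof of Theorem 2 in Case (ii)

Here $n_1=0$ and $k=\alpha^2N+O(1)$. Let $\mathbb E$ denote the average over regular positions. By Lemma 7, $\sigma=\alpha N\,\mathbb Es+O(\varepsilon)N$.

Suppose first that $\deg_YV\ge t+2$. Then $\operatorname{wdeg}V\ge(\tau+2)k$, so Lemma 6(c) gives $\mathbb Es\ge(\tau+1)\alpha-O(\varepsilon)$. With (9), this implies $(\tau+1)\beta\ge2-O(\varepsilon)$. Therefore
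$$\mathbb E\psi\le1-(\tau+1)\alpha\beta+O(\varepsilon)\le-(\tau+1)\beta(\alpha-1/2)+O(\varepsilon).$$
This contradicts (10) for small $\varepsilon$.

Hence $\deg_YV\le t+1$, and (11) holds. From $\operatorname{wdeg}U\ge tk$ we get $\mathbb Es\ge t\alpha-O(\varepsilon)$. Then (11) gives $1-t\alpha\beta\ge-O(t\varepsilon)$, so $t$ is bounded independently of $\varepsilon$.

Suppose survivors occur for arbitrarily small $\varepsilon$. Passing to a convergent subsequence, we obtain an even $t$ and a distribution on the integers $1\le s\le t-1$ with
$$\mathbb Es\ge t\alpha,\qquad\mathbb E\chi\ge0.$$
Put $r=t-s$ and $z=t\beta$. Then $1\le\mathbb Er\le z$. Since $\beta<1/2$, it follows that $t\ge4$. Also $0\le\mathbb E\chi\le1-\alpha z$, so $z<2$.

Let $\chi_1=z-z^2+\beta$, which is the value of $\chi$ at $r=1$. For integers $r\ge1$ we have $r^2-1\ge3(r-1)$, and hence
$$\chi\le\chi_1+(r-1)(2z+\beta-3).$$
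If $2z+\beta>3$, then $z>5/4$. Using $\mathbb Er\le z$ and $\beta\le z/4$, we find
$$\mathbb E\chi\le(z-1)(z-3)+\beta z\le\tfrac14(5z-6)(z-2)<0,$$
which is impossible. Therefore $2z+\beta\le3$, and
$$0\le\mathbb E\chi\le\chi_1=\beta(t+1-t^2\beta).$$
Together with $z\ge1$, this gives $1/t\le\beta\le(t+1)/t^2$, contrary to (ii). ∎
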